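\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbf{Q}}\def\Z{\mathbf{Z}}\def\N{\mathbf{N}}
\def\qp{\mathbf{Q}_p}\def\zp{\mathbf{Z}_p}\def\cp{\mathbf{C}_p}
\def\R{\mathscr{R}}\def\Ed{\mathscr{E}^\dagger}\def\B{\mathscr{B}}
\def\K{\mathscr{K}}\def\D{\mathscr{D}}\def\M{\mathscr{M}}
\def\e{\mathbf{e}}\def\G{\mathbf{G}}
\def\Iw{\mathrm{Iw}}\def\Tw{\mathrm{Tw}}\def\SL{\mathrm{SL}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\trdeg}{trdeg}

\title{$p$-adic regulators in the cyclotomic tower and Kuz'min's conjecture}
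\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be an Artin representation of the absolute Galois group of $\Q$ which is
tamely ramified and absolutely irreducible at an odd prime $p$. We prove that the
images of the $p$-adic regulators of units and of higher $K$-groups, twisted by
the characters of the cyclotomic $\zp$-extension, eventually leave every proper
subvariety of a product of Grassmannians. A version for reducible representations
gives Kuz'min's weak conjecture on the $p$-adic regulator, and its analogue for
all odd $K$-groups, for every number field which is totally ramified at $p$ and
whose degree divides some $p^f+1$. The proof rests on an algebraic independence
theorem for Mellin transforms of tame $(\varphi,\Gamma)$-modules.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This article concerns the position of the units and of the odd $K$-groups of a
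number field inside their local counterparts at $p$, as one climbs the cyclotomic
tower. We show that tame, non-abelian ramification at $p$ forces this position to
be general. As a consequence, we prove Kuz'min's weak conjecture for a class of
fields in which every degree and every signature occurs.

Let $p$ be an odd prime, $F$ a number field and $F_m$ the $m$-th layer of its
cyclotomic $\zp$-extension. For $j\geq1$, the étale Chern class followed by the
Bloch--Kato logarithm gives a regulator
\[ r_j\colon K_{2j-1}(\mathscr{O}_{F_m})\otimes\qp\longrightarrow F_m\otimes\qp , \]
and $r_1$ is the $p$-adic logarithm on units. The weak Leopoldt theorem controls
its kernel.

\begin{theorem}[\cite{Iw}, \cite{So}]
For fixed $j$, the dimension of $\ker r_j$ is bounded independently of $m$.
\end{theorem}

This determines the dimension of the image, up to a bounded error, but says
nothing about its position. For $j=1$, statements of general position, such as the
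strong Leopoldt conjecture of Calegari and Mazur \cite{CM}, are usually derived
from the conjectural algebraic independence of $p$-adic logarithms. The classical
transcendence theorems handle linear forms \cite{Br} and give half of the expected
rank of a matrix of logarithms \cite{Wa}. They do not apply when $j\geq2$.

\subsection{Kuz'min's regulator}

Consider the symmetric bilinear form
\[ S_j(x,y)=\mathrm{Tr}_{F_m/\Q}\big(r_j(x)\,r_j(y)\big). \]
Kuz'min \cite{K1} used the determinant of $S_1$ to attach a $p$-adic regulator to
a number field of arbitrary signature. He conjectured that it never vanishes, and
he proposed the following weak (or ``feeble'') form of this conjecture.

\begin{conjecture}[{\cite{K1}, \cite[Conj.~4]{K5}}]\label{conj}
There is an $n_0$ such that, for $m>n\geq n_0$, the form $S_1$ is non-degenerate
on the relative units of $F_m/F_n$.
\end{conjecture}

For totally real fields and CM fields this amounts to the weak Leopoldt theorem.
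Kuz'min treated further special types of fields in \cite{K1,K2}. He proved the
conjecture for $p$-extensions of abelian fields in \cite{K3} and, at the prime
$2$, for $2$-extensions of CM fields with vanishing $\mu$-invariant in \cite{K4}.
Already for a complex cubic field it asks for the non-vanishing of infinitely many
$2\times2$ determinants of linear forms in logarithms, as in the four exponentials
problem.

\subsection{The tamely ramified case}

Our first result is the following.

\begin{theorem}[\S\ref{secK}]\label{thmA}
Let $F$ be a number field of degree $e$ which is totally ramified at $p$, and
suppose that $e$ divides $p^f+1$ for some $f\geq1$. For every $j\geq1$ there is an
$n_0$ such that, for $m>n\geq n_0$, the form $S_j$ is non-degenerate on the kernel
of the norm
\[ K_{2j-1}(\mathscr{O}_{F_m})\otimes\qp\longrightarrow
   K_{2j-1}(\mathscr{O}_{F_n})\otimes\qp . \]
In particular, Conjecture \ref{conj} holds for $(F,p)$.
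\end{theorem}

The hypothesis is local: any polynomial of degree $e$ which is Eisenstein at $p$
defines such a field. Thus the signature is arbitrary, and the Galois group may be
the full symmetric group.

Theorem \ref{thmA} comes from a statement about all algebraic relations. Let $V$
be an Artin representation of $\mathrm{Gal}(\overline\Q/\Q)$ over a finite
extension of $\qp$, and let $\eta$ be a character of finite order of
$\Gamma=\mathrm{Gal}(\Q_\infty/\Q)$. For $j\in\Z$, let
\[ L_j(\eta)\subseteq V\otimes\cp \]
be the image of the $\eta$-part of the global $H^1$ of $V(j)$ under the
Bloch--Kato logarithm if $j\geq1$, and under the dual exponential if $j\leq0$ (see
\S\ref{secglob}). For almost all $\eta$, its dimension $k_j$ is the multiplicity
of $(-1)^{j-1}$ as an eigenvalue of complex conjugation on $V$.

\begin{theorem}[Thm.~\ref{thmglob}]\label{thmB}
Suppose that the restriction of $V$ to a decomposition group at $p$ is tamely
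ramified and absolutely irreducible. Let $J\subseteq\Z$ be finite, and let
\[ Z\subsetneq\prod_{j\in J}\mathrm{Gr}(k_j,V\otimes\cp) \]
be a closed subvariety, defined over $\cp$. Then $(L_j(\eta))_{j\in J}$ lies in
$Z$ for only finitely many $\eta$.
\end{theorem}

\begin{corollary}\label{corminors}
Let $F$ have prime degree $\ell$ and signature $(r_1,r_2)$. Suppose that $p$ is
totally ramified in $F$ and is a primitive root modulo $\ell$. For $\eta$ of order
$p^m$, form the matrix
\[ \Big(\sum_{g\in\mathrm{Gal}(F_m/F)}\eta(g)^{-1}\log_p\sigma(gu)\Big)_{u,\sigma}, \]
where $u$ runs through the units of $F_m$ and $\sigma$ through the $\ell$
embeddings $F_m\to\cp$ which extend a fixed embedding of $\Q_m$. For almost all
$\eta$, any $r_1+r_2$ of its columns are linearly independent.
\end{corollary}

The weak Leopoldt theorem only provides one independent set of $r_1+r_2$ columns.

\begin{remark}\leavevmode
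\begin{itemize}
\item We do not prove Conjecture \ref{conj} in general. The method gives nothing
when $V$ is abelian at $p$, in particular when $p$ is unramified, and it does not
cover wild ramification. The finite exceptional sets are not effective.
\item The preprint \cite{ATG} describes a recent transcendence result which is
applied to the Leopoldt and Gross--Kuz'min conjectures. We have not examined that
result and we do not use it. A proof of the algebraic independence of $p$-adic
logarithms would contain the case $j=1$ of Theorem \ref{thmA}. It would not
contain the case $j\geq2$, nor Theorem \ref{thmB}, which involves higher
regulators and subvarieties with transcendental coefficients.
\end{itemize}
\end{remark}

\subsection{The proof}

Apart from duality, the only global input is the weak Leopoldt theorem. It shows
that $L_j(\eta)$ is spanned by the regulators of fixed classes in local Iwasawa
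cohomology. We prove that \emph{any} such classes have regulators in general
position.

\subsubsection{Interpolation}
The explicit reciprocity laws of Cherbonnier--Colmez \cite{CC} and Nakamura
\cite{Na} express the regulators of a class $z$ through the values of
$\partial^{-j}z$ at roots of unity, where $\partial$ is the connection on the
$(\varphi,\Gamma)$-module. By interpolating the powers of $\partial$, Rodrigues
Jacinto \cite{RJ} extended the resulting twisted sums to analytic functions on
discs around the very ramified characters, for every de Rham representation. In
the tame case we construct a single bounded function, on a finite covering of the
boundary annulus of weight space. A relation which holds for infinitely many
$\eta$ then holds identically.

\subsubsection{A dense set of poles}
After each row of the matrix of these functions is multiplied by a suitable
factor, its entries have the form
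\[ \text{(analytic function)}+\sum_s\frac{a_s}{X-X_s}. \]
Here $s$ runs through arithmetic progressions of fractional weights, and the $a_s$
decay exponentially. These are $p$-adic analogues of the series studied by Borel
\cite{Bo}. Their poles accumulate, but they have Laurent expansions and obey an
identity theorem.

\subsubsection{From residues to a Lie algebra}
At a pole of large weight, the residue of one row is a multiple of the value of
the preceding row. Taking residues therefore defines derivations which preserve
the ideal of algebraic relations, much as Écalle's alien derivations do \cite{Ec}.
These derivations generate a product of special linear Lie algebras. The outcome
is a functional transcendence statement in the spirit of Ax's theorem \cite{Ax}.

\subsection{Plan of the article}

Section I is local and contains the three steps above. Section II applies the
result to global classes and proves the statements of this introduction.

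\section*{Notation}

\begin{itemize}
\item We fix $\overline\Q\subseteq\cp$ and primitive $p^n$-th roots of unity
$\zeta_n$ with $\zeta_{n+1}^p=\zeta_n$. For $a\in\zp^\times$, let $\sigma_a$ be
given by $\zeta_n\mapsto\zeta_n^a$. Put $\Delta=\mu_{p-1}$, so that
$\Gamma=\zp^\times/\Delta$, and let $\gamma\in\Gamma$ be the image of $\exp(p)$.

\item The letter $\eta$ denotes a character $\Gamma\to\cp^\times$ of finite order,
and $X_\eta=\eta(\gamma)-1$. ``Almost all'' means ``all but finitely many''.

\item The coefficient field $E\subseteq\cp$ is finite over $\qp$, and we enlarge
it when necessary. We identify $\Lambda=\mathscr{O}_E[[\Gamma]][1/p]$ with
$\mathscr{O}_E[[X]][1/p]$ through $\gamma=1+X$.

\item $\R$ is the Robba ring over $E$, $\Ed$ is its subring of bounded elements,
and $\R^+$ is the ring of analytic functions on the open unit disc. The variable
is called $T$ on $(\varphi,\Gamma)$-modules and $X$ on weight space. We write
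$|\cdot|_\rho$ for the Gauss norm of radius $\rho$, and we put $t=\log(1+T)$,
$\partial=(1+T)\frac{d}{dT}$ and $\rho_1=|\zeta_1-1|$. The operators $\varphi$,
$\psi$, $\sigma_a$ are the usual ones.

\item If $\eta$ has order $p^m$, then $H^i(\qp,W)_\eta$ is the $\eta$-eigenspace
of $H^i(\qp\Q_m,W)\otimes_E\cp$. We write $H^i_\Iw(\qp,W)$ for Iwasawa cohomology
along the $\zp$-extension. A class $z=(z_m)_m$ has specializations
$z_\eta=\sum_g\eta(g)^{-1}g z_m$, and
$(\lambda z)_\eta=\lambda(X_\eta)z_\eta$ for $\lambda\in\Lambda$. The same
notation is used for global cohomology.
\end{itemize}

We use the standard descent statement (cf.~\cite{PR}): if $H^2_\Iw$ is a torsion
module then, for almost all $\eta$, we have $H^2_\eta=0$ and a given maximal
$\Lambda$-free family in $H^1_\Iw$ specializes to a basis of $H^1_\eta$. Over
$\qp$, the module $H^2_\Iw$ is always torsion and $H^1_\Iw$ has rank $\dim W$.

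\renewcommand{\thesection}{\Roman{section}}

\section{The local regulators of a tame representation}

\subsection{Main result}

Let $V$ be an $E$-linear representation of $\mathrm{Gal}(\overline\Q_p/\qp)$ with
finite image. Put $\D(V)=\mathbf{D}_{\rm dR}(V)\otimes_E\cp$, which is canonically
$V\otimes_E\cp$. We identify $\mathbf{D}_{\rm dR}(V(j))$ with
$\mathbf{D}_{\rm dR}(V)$ by means of $t^{-j}$, and the $\eta$-eigenline of
$\qp\Q_m\otimes_{\qp}\cp$ with $\cp$ by multiplication. For almost all $\eta$, the
Bloch--Kato logarithm ($j\geq1$) or the dual exponential ($j\leq0$) is then an
isomorphism \cite[\S3]{BK}
\[ \reg_{j,\eta}\colon H^1(\qp,V(j))_\eta\xrightarrow{\ \sim\ }\D(V). \]

Write $V=\bigoplus_aV_a^{\oplus m_a}$, with the $V_a$ absolutely irreducible and
pairwise non-isomorphic. The group
\[ \G_V=\prod_a\SL(\D(V_a)) \]
acts on $\D(V)$, in the same way on all copies of each $\D(V_a)$.

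\begin{theorem}\label{thmloc}
Suppose that $V$ is tamely ramified, and let $J\subseteq\Z$ be finite. For
$j\in J$, let $z_{j,1},\dots,z_{j,k_j}\in H^1_\Iw(\qp,V(j))$, and put
\[ v(\eta)=\big(\reg_{j,\eta}((z_{j,k})_\eta)\big)_{j,k}\in\prod_{j\in J}\D(V)^{k_j}. \]
Let $\Phi$ be a polynomial function on this product which is homogeneous on each
factor $\D(V)^{k_j}$. Then, for almost all $\eta$,
\[ \Phi(v(\eta))=0\quad\Longrightarrow\quad
   \Phi(g\,v(\eta))=0\ \text{ for all } g\in\G_V^J. \]
\end{theorem}

In \S\ref{sectame} and \S\ref{secmellin} we write the regulators as values of
Mellin transforms. In \S\ref{secborel} we determine the poles of these transforms,
and in \S\ref{secind} we prove that they are algebraically independent. The
theorem is deduced in \S\ref{secend}.

\subsection{Tame $(\varphi,\Gamma)$-modules}\label{sectame}

\subsubsection{Fractional powers of $T$}

For $\nu\in\zp$, let $\e_\nu$ be a symbol standing for $(T^{p-1})^\nu$, with the
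rules $\e_\nu\e_{\nu'}=\e_{\nu+\nu'}$ and $\e_1=T^{p-1}$. The module
$\R_\nu=\R\e_\nu$ depends only on the class of $\nu$ in $\zp/\Z$. Multiplication
by $p$ is bijective on this group. Using the binomial series, set
\[ \sigma_a\e_\nu=\big((\sigma_aT/T)^{p-1}\big)^\nu\e_\nu,\qquad
   \varphi\,\e_\nu=\big((\varphi T/T^p)^{p-1}\big)^\nu\e_{p\nu},\qquad
   \frac{d\e_\nu}{dT}=\frac{(p-1)\nu}{T}\,\e_\nu . \]
The first series converges for $|T|<1$, and the second for $\rho_1<|T|<1$. Define
$\psi\colon\R_{p\nu}\to\R_\nu$ by $\psi(h\,\varphi\e_\nu)=\psi(h)\e_\nu$. We have
$\psi\partial=p\,\partial\psi$ and $\partial\sigma_a=a\,\sigma_a\partial$. With
$x^{(i)}=\psi((1+T)^{-i}x)$, every $x\in\R_\nu$ is the sum of the
$(1+T)^i\varphi(x^{(i)})$ for $i$ modulo $p$. In particular,
\begin{equation}\label{decomp}
x=\varphi\psi x+\sum_{\delta\in\Delta}\sigma_\delta\big((1+T)\varphi(x^{(1)})\big)
\qquad\text{if } x\in\R_\nu^\Delta .
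\end{equation}

Let $e$ be prime to $p$. By an \emph{orbit} we mean an orbit $O$ of multiplication
by $p$ on $\frac1e\Z/\Z$. For $c\in E^\times$, let $D(O,c)$ be
$\bigoplus_{\nu\in O}\Ed\e_\nu$ with the Frobenius $c\varphi$. Its operator $\psi$
is $c^{-1}\psi$. Rescaling the summands shows that, up to isomorphism, $D(O,c)$
depends only on $O$ and $c^{|O|}$. The next lemma is the analogue in
characteristic zero of a description given by Berger \cite{Be}.

\begin{lemma}\label{lemtame}
Let $V$ be absolutely irreducible and tamely ramified, with finite image. For $e$
sufficiently divisible and $E$ large enough, $\mathbf{D}^\dagger(V)\cong D(O,c)$
for an orbit $O$ and a root of unity $c$.
\end{lemma}

\begin{proof}
Consider the algebra
\[ A=\bigoplus_{\nu\in\frac1e\Z/\Z}\mathbf{B}^\dagger_{\qp}\e_\nu
    =\mathbf{B}^\dagger_{\qp}[U]/(U^e-T^{p-1}),\qquad U=\e_{1/e}. \]
It has $e$ homomorphisms $\iota$ to $\mathbf{B}^\dagger$. They commute with
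$\varphi$, because $\varphi(\iota U)$ and $\iota(\varphi U)$ are $e$-th roots of
$\varphi(T)^{p-1}$ with the same reduction modulo $p$. Hence
$A=\mathbf{D}^\dagger(V_e)$, where $V_e$ is the permutation representation on the
$\iota$, for the action $g\cdot\iota=g\circ\iota\circ g^{-1}$.

The reduction $u\in\cp^\flat$ of $\iota U$ has valuation $p/e$. For $g$ in the
inertia group, $(g\cdot\iota)(U)/\iota(U)$ is the root of unity congruent to
$g(u)/u$. This is $\theta(g)^p$, where $\theta$ is the fundamental tame character
of order $e$. Thus inertia acts on $V_e$ through the regular representation of its
cyclic quotient of order $e$.

Frobenius permutes the characters of this quotient by raising them to the $p$-th
power, so $V_e$ has as many irreducible constituents as there are orbits. These
constituents therefore correspond to the summands $D(O,1)$ of $A\otimes E$.
Finally, an irreducible tame representation is determined by its restriction to
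inertia up to an unramified twist. Here the twist has finite order, since $V$ and
$V_e$ have finite image.
\end{proof}

Let $\R_\nu^\circ$ be the space of the $h\e_\nu$ for which $h$ converges on
$\rho_1^p<|T|<1$.

\begin{lemma}\label{lemradius}
The operator $\psi$ maps the elements which converge on $\rho_1<|T|<1$
continuously to $\R^\circ_\nu$. If $x\in\bigoplus_{\nu\in O}\R_\nu$ and
$\psi x=cx$ with $c\neq0$, then $x_\nu\in\R^\circ_\nu$ for all $\nu\in O$.
\end{lemma}

\begin{proof}
For $\rho\geq\rho_1$, the map $\varphi$ is a finite étale covering from
$\rho<|T|<1$ onto $\rho^p<|T|<1$, and $\varphi(\e_\nu)/\e_{p\nu}$ is a unit on the
source. So $\psi$ takes elements which converge on the first annulus to elements
which converge on the second. The last assertion follows by iteration.
\end{proof}

\subsubsection{The reciprocity law}

Let $V$ be as in Lemma \ref{lemtame}, and let $D=\bigoplus_{\nu\in O}\R_\nu$. By
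theorems of Fontaine and Cherbonnier--Colmez \cite{CC}, $H^1_\Iw(\qp,V(j))$ is the
space of $z\in D(O,c)$ such that $\psi z=cz$ and $\sigma_\delta z=\delta^{-j}z$
for $\delta\in\Delta$. We say that $x\in D^\Delta$ \emph{represents} $z$ if
\[ \psi x=cp^{-j}x\qquad\text{and}\qquad
   \begin{cases}x=\partial^{-j}z&\text{when } j\leq0,\\
   \partial^jx=z&\text{when } j\geq1.\end{cases} \]

The operator $\partial$ has finite-dimensional kernel and cokernel on $D$: one
integrates term by term, and the $p$-adic absolute values of the denominators
decrease at most polynomially. Moreover, $\partial^jx=z$ implies
$(\psi-cp^{-j})x\in\ker\partial^j$. So the represented classes form a subspace of
finite codimension. Multiplying by non-zero elements of $\Lambda$, we see that
\emph{there is a maximal free family consisting of represented classes}.

For large $n$, the fibre of $D$ at $T=\zeta_n-1$ is
$\qp(\zeta_n)\otimes\mathbf{D}_{\rm dR}(V)$, and the Frobenius of $D$ induces the
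inclusion of each fibre in the next. The reciprocity law is the following
statement. \emph{If $x$ represents $z$ and $n$ is large, then the logarithm
($j\geq1$) or the dual exponential ($j\leq0$) of the image of $z$ in
$H^1(\qp(\zeta_n),V(j))$ is the image of $x$ in this fibre, multiplied by a
non-zero constant which depends only on $j$ and $n$.} For $j\leq0$ this is
\cite[Thm.~IV.2.1]{CC}. For $j\geq1$ it is \cite[Thm.~3.10]{Na} with $h=1$: the
Hodge--Tate weights vanish, so $\mathbf{N}_{\rm rig}(D)=D$, and the big
exponential is $t\partial$, which acts by $-j$ on the specializations in question.
See \cite{RJ} for a uniform formulation with twists by characters.

Choose $e$-th roots $U_n$ of $(\zeta_n-1)^{p-1}$, and let $\mathrm{ev}_n$ be
evaluation at $T=\zeta_n-1$, $\e_{1/e}=U_n$. Since $p\nmid e$, we can arrange that
$\mathrm{ev}_{n+1}\circ\varphi=\mathrm{ev}_n$. The linear forms
$x\mapsto c^{-n}\mathrm{ev}_n(x_{p^n\nu})$, $\nu\in O$, are then compatible with
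the inclusions between the fibres. They define coordinates on $\D(V)$ which do not
depend on $n$. For $\eta$ of large conductor $p^n$, the reciprocity law reads
\begin{equation}\label{rec}
\reg_{j,\eta}(z_\eta)=C_{j,n}\,\big(c^{-n}\ell_\eta(x_{p^n\nu})\big)_{\nu\in O},
\qquad
\ell_\eta(y)=\sum_{a\in(\Z/p^n)^\times}\eta(a)^{-1}\mathrm{ev}_n(\sigma_ay),
\end{equation}
where $C_{j,n}\neq0$ does not depend on $V$.

\subsection{The Mellin transform}\label{secmellin}

\subsubsection{A change of variable}

Write $\lambda(k)=p^{-1}\log(1+pk)=k+p\,g(k)$. Then $g\in\zp\langle k\rangle$ and
$g(0)=0$. Consider the Mahler expansions
$\binom{g(k)}{r}=\sum_ia_{r,i}\binom ki$, and put
\[ \Theta=1+\sum_{r,i\geq1}a_{r,i}\,\varphi(T)^r(1+T)^i\,\frac1{i!}\frac{d^i}{dT^i}. \]
By construction, $\Theta(1+T)^k=(1+T)^{\lambda(k)}$ for $k\in\zp$. Thus $\Theta$
is a form of Colmez's direct image by the diffeomorphism $\lambda$ \cite{Co}. We
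pair $\R_\mu$ with $\R_{-\mu}$ by $\{x,y\}=\res\big(xy\,\frac{dT}{1+T}\big)$, and
we put $|h\e_\mu|_\rho=|h|_\rho$.

\begin{lemma}\label{lemtheta}
For $p^{-1/2p}\leq\rho<1$, the series $\Theta$ converges in the operator norm
attached to $|\cdot|_\rho$, uniformly in $\mu\in\zp$, and $\|\Theta-1\|\leq\rho$.
The same holds for its adjoint $\Theta^*$. Hence both are automorphisms of
$\R_\mu$ which preserve the bounded elements.
\end{lemma}

\begin{proof}
The $a_{r,i}$ lie in $\zp$. Since $r!\binom gr\in\zp\langle k\rangle$, they also
lie in $(i!/r!)\zp$. Hence
$|a_{r,i}|\leq\rho^{2p(\lfloor i/p\rfloor-\lfloor r/p\rfloor)}$. We have
$|\varphi(T)|_\rho=\rho^p$, and the operator $\frac1{i!}\frac{d^i}{dT^i}$ and its
adjoint have norm at most $\rho^{-i}$. So the term of index $(r,i)$ has norm at
most $\rho^N$, where
\[ N=\big(2p\lfloor i/p\rfloor+p-i\big)+\big(pr-2p\lfloor r/p\rfloor-p\big). \]
The first bracket is at least $1$ and tends to infinity with $i$. As $p\geq3$, the
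second is at least $0$ and tends to infinity with $r$.
\end{proof}

\subsubsection{Interpolation}

For $x\in\R_\nu$, define
\[ \M(x)=\Theta(x^{(1)})\in\R_{\nu/p}, \]
and rename its variable $X$. Let $\Tw$ be the automorphism
$1+X\mapsto\exp(p)(1+X)$, extended to $\R_\mu$ by
$\Tw\,\e_\mu=((\Tw X/X)^{p-1})^\mu\e_\mu$. The maps $\M$ and $\Tw^{\pm1}$ preserve
boundedness.

\begin{proposition}\label{propmellin}
Let $\nu\in\frac1e\Z/\Z$ and $x\in\R_\nu$.
\begin{itemize}
\item[(i)] We have $\M(\sigma_{\exp(p)}x)=(1+X)\M(x)$ and
$\M(\partial x)=\Tw\,\M(x)$.
\item[(ii)] If $x$ is fixed by $\Delta$ and $\eta$ has large conductor $p^n$, then
\[ \ell_\eta(x)=(p-1)\,G(\eta^{-1})\,\M(x)(X_\eta). \]
Here $G(\eta^{-1})=\sum_a\eta(a)^{-1}\zeta_n^a$, and $\e_{1/e}$ is evaluated at an
$e$-th root of $X_\eta^{p-1}$ which depends only on $\eta$.
\end{itemize}
\end{proposition}

\begin{proof}
Each identity below is linear in $y=h\e_\mu$. After division by $\e_\mu$, both of
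its sides are continuous in $h$ and, by Lemma \ref{lemtheta}, in $\mu\in\zp$. If
$h$ is a Laurent polynomial and $\mu$ is a large integer, then $y$ is a
polynomial, and such $\mu$ are dense in $\zp$. It is therefore enough to check the
identities for $y=(1+T)^k$, $k\in\N$.

(i) For $a=\exp(p)$, we have $(\sigma_ax)^{(1)}=(1+T)^{(a-1)/p}\sigma_ax^{(1)}$
and $(\partial x)^{(1)}=(1+p\partial)x^{(1)}$. We must show that
\[ \Theta\big((1+T)^{(a-1)/p}\sigma_ay\big)=(1+T)\Theta y,\qquad
   \Theta(1+p\partial)y=\Tw\,\Theta y. \]
For $y=(1+T)^k$, these follow from $\lambda(\frac{a-1}p+ak)=1+\lambda(k)$ and
$1+pk=\exp(p\lambda(k))$.

(ii) The number $\mathrm{ev}_n(\sigma_a\varphi\psi x)$ depends only on $a$ modulo
$p^{n-1}$, so $\ell_\eta(\varphi\psi x)=0$. Write $x^{(1)}=y=h\e_\mu$. Since
$1+X_\eta$ has order $p^{n-1}$, the number
$u_a=((\zeta_{n-1}^a-1)/X_\eta)^{p-1}$ is a principal unit. We take
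$u_1^{-1/e}U_{n-1}$ as the value of $\e_{1/e}$ at $X_\eta$. By \eqref{decomp}, the
assertion becomes
\[ \sum_a\eta(a)^{-1}\zeta_n^a\,h(\zeta_{n-1}^a-1)\,u_a^\mu
   =G(\eta^{-1})\,(\e_{-\mu}\Theta y)(X_\eta). \]
For $y=(1+T)^k$, both sides equal
$X_\eta^{-(p-1)\mu}G(\eta^{-1})\,\eta(1+pk)$.
\end{proof}

\subsection{Borel series}\label{secborel}

\subsubsection{Laurent expansions}

Put $\Sigma=\frac1e\Z\subseteq\zp$. For $s\in\Sigma$, let $X_s=\exp(ps)-1$ and
$\langle s\rangle=1+|s|_\infty$, where $|\cdot|_\infty$ is the real absolute
value. For $s\neq s'$ we have
\begin{equation}\label{liouville}
|X_s-X_{s'}|=|p(s-s')|\geq\big(pe\,|s-s'|_\infty\big)^{-1}.
\end{equation}
Let $\B\subseteq\R$ be the set of series
\[ f=f^++\sum_{s\in\Sigma}\sum_{m=1}^M\frac{a_{s,m}}{(X-X_s)^m}, \]
where $f^+\in\R^+$, $M\geq1$, and the $a_{s,m}\in E$ are \emph{rapidly
decreasing}: $|a_{s,m}|=O(\langle s\rangle^{-A})$ for every $A$.

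\begin{lemma}\label{lemborel}\leavevmode
\begin{itemize}
\item[(i)] The coefficients $a_{s,m}$ are determined by $f$.
\item[(ii)] Termwise expansion at $X_s$ gives a Laurent series
$f_s\in E((X-X_s))$. For $k\geq0$, its coefficient of degree $k$ is
$O(\langle s\rangle^{M+k})$.
\item[(iii)] The set $\B$ is a subring of $\R$, and $f\mapsto f_s$ is a ring
homomorphism.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that $f=0$. For every polynomial $q$,
\[ 0=\res(qf\,dX)=\sum_{s,m}a_{s,m}\,\frac{q^{(m-1)}(X_s)}{(m-1)!}, \]
where $q^{(m-1)}$ denotes the derivative of order $m-1$. Fix $s_0$ and $n$. Choose
a polynomial $\omega$ whose values on $p\zp$ are congruent modulo $p$ to those of
the characteristic function of $X_{s_0}+p^n\zp$. Uniformly on $p\zp$, the powers
$\omega^{p^k}$ tend to this function, and each of their derivatives tends to $0$.
Take $q=(X-X_{s_0})^{M-1}\omega^{p^k}$, and let first $k$ and then $n$ tend to
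infinity. This gives $a_{s_0,M}=0$, and we conclude by induction on $M$.

(ii) By \eqref{liouville}, the term of index $(s',m)$, $s'\neq s$, contributes
$O\big(|a_{s',m}|\langle s'\rangle^{m+k}\langle s\rangle^{m+k}\big)$. The
contribution of $f^+$ is bounded.

(iii) Let $f,g\in\B$, and let $f^N,g^N$ be their truncations to
$\langle s\rangle\leq N$. The product $f^Ng^N$ is meromorphic with finitely many
poles, and its Laurent coefficients at $X_s$ tend to those of $f_sg_s$. Each of
its polar coefficients is a sum of boundedly many products of a polar coefficient
of one factor and a coefficient of bounded degree of the other. By (ii), the polar
coefficients are therefore rapidly decreasing, uniformly in $N$. Hence the sum of
the principal parts of $f^Ng^N$ converges in $\R$ to the sum of those of the
$f_sg_s$, and the analytic parts converge in $\R^+$. Thus $fg\in\B$. The same
uniform bounds allow us to pass to the limit in (ii), which gives $(fg)_s=f_sg_s$.
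\end{proof}

Write $f[s]$ for the constant term of $f_s$. For $\nu\in\frac1e\Z/\Z$, put
\[ \Sigma_\nu=(p-1)(\nu+\Z)\subseteq\Sigma . \]
These progressions are pairwise disjoint, and each of them is dense in $\zp$.

\begin{lemma}\label{lemidentity}
Let $f\in\B$. If $f[s]\to0$ as $s\to+\infty$ in $\Sigma_\nu$, then $f=0$.
\end{lemma}

\begin{proof}
Fix $s_0\in\Sigma$; the implied constants below may depend on it. Choose
$s_n\in\Sigma_\nu$ with $v_p(s_n-s_0)=n$ and $p^n\leq s_n\ll p^n$. We claim that
$|s_n-s|\gg\langle s\rangle^{-1}$ for $s\neq s_0,s_n$, uniformly in $n$. If
$v_p(s-s_0)<n$, then $|s_n-s|=|s_0-s|$ and \eqref{liouville} applies. Otherwise
$|s-s_0|_\infty\geq p^n/e$. Then $|s_n-s|_\infty\ll\langle s\rangle$, and
\eqref{liouville} applies again.

It follows that $f[s_n]$ differs by a bounded quantity from the value at $X_{s_n}$
of the principal part of $f$ at $X_{s_0}$. Since $X_{s_n}\to X_{s_0}$, this
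principal part vanishes. As $s_0$ is arbitrary, $f$ lies in $\R^+$. Then
$f(X_{s_0})=\lim f[s_n]=0$ for every $s_0$, and so $f=0$.
\end{proof}

\subsubsection{The poles of a Mellin transform}

On the annulus $\rho_1^p<|T|<\rho_1$, the function $t$ is a coordinate and
$|T/t-1|<1$. Writing $\e_\nu=(t^{p-1})^\nu\,((T/t)^{p-1})^\nu$, we can expand any
$x\in\R^\circ_\nu$ as
\[ x=\sum_{s\in(p-1)\nu+\Z}[x]_s\,t^s . \]
The operator $\sigma_a$ multiplies $(t^{p-1})^\nu t^n$ by $(a^{p-1})^\nu a^n$. Put
\[ \mathscr{X}_\nu=(\R_\nu^\circ)^\Delta,\qquad
   \mathscr{Y}_\nu=\{y\in\R^\circ_{-\nu}:\sigma_\delta y=\delta^{-1}y
   \text{ for }\delta\in\Delta\}. \]
The expansion of an element of $\mathscr{X}_\nu$ is supported on $\Sigma_\nu$. For
$x\in\mathscr{X}_\nu$ and $y\in\mathscr{Y}_\nu$, define
\[ \M'(y)=\frac{p-1}{1+X}\,(\Theta^*)^{-1}(y^{(-1)}),\qquad
   B(x,y)=\M(x)\M'(y)\in\R . \]
Clearly
\begin{equation}\label{rankone}
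B(x,y)B(x',y')=B(x,y')B(x',y).
\end{equation}
The residue computation which follows is of the kind used by Colmez for the
Iwasawa pairing \cite{Co}.

\begin{proposition}\label{proppoles}
The series $B(x,y)$ belongs to $\B$, and modulo $\R^+$ it equals
\[ \sum_{s\in\Sigma_\nu}\frac{[x]_s\,[y]_{-1-s}}{X-X_s}
  -\sum_{s\in\Sigma_{\nu/p}}\frac{[\psi x]_s\,[\psi y]_{-1-s}}{X-X_s}. \]
\end{proposition}

\begin{proof}
The linear form $h\mapsto\res(h\frac{dT}{1+T})$ is invariant under $\psi$, and
$\{\sigma_\delta u,\sigma_\delta v\}=\delta^{-1}\{u,v\}$. So \eqref{decomp} gives
\[ \{x,y\}-\{\psi x,\psi y\}=(p-1)\{x^{(1)},y^{(-1)}\}=\res\big(B(x,y)\,dX\big). \]
Residues can be computed in the coordinate $t$, so that
$\{x,y\}=\sum_s[x]_s[y]_{-1-s}$. By Lemma \ref{lemradius}, the same formula
applies to $\psi x$ and $\psi y$.

Now replace $x$ by $\sigma_{\exp(p)}^kx$. This multiplies $B(x,y)$ by $(1+X)^k$,
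and it multiplies $[x]_s$ and $[\psi x]_s$ by $(1+X_s)^k$. Hence $B(x,y)$ and the
series in the statement have the same residue against every polynomial, and their
difference lies in $\R^+$.

Finally, $[x]_s[y]_{-1-s}=O((\rho'/\rho)^s)$ for all
$\rho,\rho'\in(\rho_1^p,\rho_1)$, and similarly for $\psi x,\psi y$. The
numerators therefore decay exponentially as $s\to\pm\infty$.
\end{proof}

For each $\nu\in\frac1e\Z/\Z$ we fix $y_\nu\in\mathscr{Y}_\nu$ such that
\begin{equation}\label{ynu}
\M'(y_\nu)\neq0\qquad\text{and}\qquad[y_\nu]_{-1-s}=0\ \text{ for large } s.
\end{equation}
To find one, let $\mathrm{pr}=\frac1{p-1}\sum_\delta\delta\sigma_\delta$. The
continuous map $y\mapsto(\mathrm{pr}\,y)^{(-1)}$ does not vanish on
$(1+T)^{-1}\varphi(\R_{-\nu/p})$, so it does not vanish on some $T^n\e_{-\nu}$.
Then $y_\nu=\mathrm{pr}(T^n\e_{-\nu})$ lies in $T^n\R^+\e_{-\nu}$ and satisfies
\eqref{ynu}.

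\begin{lemma}\label{lemconst}
Suppose that $p\nu\neq\nu$. Let $s\in\Sigma_\nu$ be large, and put
$\epsilon_s=-[\psi y_{p\nu}]_{-1-s}$.
\begin{itemize}
\item[(i)] There is $\beta_s\in E$ such that, for all $x\in\mathscr{X}_\nu$, the
series $B(x,y_\nu)$ has no pole at $X_s$ and $B(x,y_\nu)[s]=\beta_s[x]_s$.
\item[(ii)] For $x\in\mathscr{X}_{p\nu}$, the residue of $B(x,y_{p\nu})$ at $X_s$
is $\epsilon_s[\psi x]_s$. If $\epsilon_s=0$, there is $\beta'_s\in E$ such that
$B(x,y_{p\nu})[s]=\beta_s'[\psi x]_s$ for all such $x$.
\end{itemize}
\end{lemma}

\begin{proof}
The assertions on poles follow from Proposition \ref{proppoles} and \eqref{ynu}.

For (i), let $x'\in\mathscr{X}_\nu$ and $y'\in\mathscr{Y}_\nu$ be the projections
of $\e_{s/(p-1)}$ and $T^{-1}\e_{-s/(p-1)}$. Then $[x']_s=[y']_{-1-s}=1$. Taking
residues at $X_s$ in \eqref{rankone}, with $y=y_\nu$, gives
$B(x,y_\nu)[s]=[x]_s\,B(x',y_\nu)[s]$.

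For (ii), approximate $\varphi x'$ and $\varphi y'$ on $\rho_1<|T|<1$ by
truncating their Laurent series, and project to the eigenspaces of $\Delta$. By
Lemma \ref{lemradius}, we obtain $x''\in\mathscr{X}_{p\nu}$ and
$y''\in\mathscr{Y}_{p\nu}$ with $[\psi x'']_s[\psi y'']_{-1-s}\neq0$. We then
argue as in (i), with $x'',y''$ in place of $x',y'$.
\end{proof}

\subsection{Algebraic independence}\label{secind}

Let $\K$ be the fraction field of $\R^+$. For $x\in\R_\nu$, write
$\M(x)=m(x)\e_\mu$, where $\mu\in\frac1e\Z\cap[0,1)$ represents $\nu/p$ and
$m(x)\in\R$.

Suppose given, for $i$ in a finite set, an orbit $O_i$ of length $d_i$, a constant
$c_i\in E^\times$, and elements
\[ x^{i,1},\dots,x^{i,d_i}\in\bigoplus_{\nu\in O_i}\R_\nu^\Delta,
   \qquad\psi x^{i,k}=c_i\,x^{i,k}. \]
Let $P_i$ be the square matrix $(m(x^{i,k}_\nu))_{\nu,k}$. We call these data
\emph{admissible} if $\det P_i\neq0$ for all $i$ and the pairs $(O_i,c_i^{d_i})$
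are distinct. We write $P=(P_i)_i$ and $\det P=(\det P_i)_i$.

\begin{theorem}\label{thmind}
For admissible data, the field $\K(P)$ has transcendence degree
$\sum_i(d_i^2-1)$ over $\K(\det P)$.
\end{theorem}

We first prove this for the matrices $Q_i=(B(x_\nu^{i,k},y_\nu))_{\nu,k}$. By
Lemma \ref{lemradius} and Proposition \ref{proppoles}, their entries lie in $\B$.
By \eqref{ynu}, we have $Q_i=\mathrm{diag}(w_\nu)P_i$, where the $w_\nu\in\R$ are
non-zero and \emph{depend only on $\nu$}.

\subsubsection{Derivations}

Let $Y=(Y_i)_i$ be a family of matrices of indeterminates, and let
$\mathfrak{I}\subseteq\R^+[Y]$ be the ideal of polynomials which vanish at $Q$.
For $\nu$ with $p\nu\neq\nu$, put
\[ \xi_\nu=\sum_{i:\,\nu\in O_i}c_i\sum_kY_{i,\nu,k}\,
   \frac{\partial}{\partial Y_{i,p\nu,k}} . \]

\begin{proposition}\label{propder}
We have $\xi_\nu\mathfrak{I}\subseteq\mathfrak{I}$.
\end{proposition}

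\begin{proof}
Let $\Phi\in\mathfrak{I}$. We may assume that $\nu\in O_{i_0}$ for some $i_0$. For
large $s\in\Sigma_\nu$, write the Laurent expansion of $Q$ as
\[ Q_s=\frac{R_s}{X-X_s}+H_s+O(X-X_s). \]
The residues $R_s$ are rapidly decreasing, and each further coefficient grows at
most polynomially in $s$. By Proposition \ref{proppoles} and Lemma \ref{lemconst},
only the rows of index $p\nu$ can have a pole at $X_s$. In the block $i$, the row
$p\nu$ of $R_s$ is $\epsilon_sc_i([x^{i,k}_\nu]_s)_k$, and the row $\nu$ of $H_s$
is $\beta_s([x^{i,k}_\nu]_s)_k$. Set
\[ \Psi=\det(Y_{i_0})\cdot\xi_\nu\Phi . \]
We claim that $\Psi(X_s,H_s)\to0$. There are two cases.

Suppose that $\beta_s\epsilon_s=0$. If $\beta_s=0$, the row $\nu$ of $H_s$
vanishes. If $\epsilon_s=0$, the rows $\nu$ and $p\nu$ of each block are linearly
dependent, by Lemma \ref{lemconst}(ii). Either way, $\Psi(X_s,H_s)=0$.

Suppose now that $\beta_s\epsilon_s\neq0$, and put $\kappa_s=\epsilon_s/\beta_s$.
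Then $R_s$ is $\kappa_s$ times the value of the vector field $\xi_\nu$ at $H_s$.
In particular, $|R_s|\ll|\kappa_s|\langle s\rangle$. By Lemma \ref{lemborel}(iii),
we have $\Phi(X,Q_s)=0$. Expand this identity in powers of $R_s$ and take its
residue. The terms of degree one give $\kappa_s(\xi_\nu\Phi)(X_s,H_s)$, so
\[ |\kappa_s|\cdot|(\xi_\nu\Phi)(X_s,H_s)|\ll|R_s|^2\langle s\rangle^A, \]
with $A$ and the implied constant independent of $s$. Therefore
$|(\xi_\nu\Phi)(X_s,H_s)|\ll|R_s|\langle s\rangle^{A+1}$. This is rapidly
decreasing, and the claim follows.

The constant term at $X_s$ of $\Psi(X,Q)\in\B$ differs from $\Psi(X_s,H_s)$ by
$O(|R_s|\langle s\rangle^{A'})$ for some $A'$, so it also tends to $0$. Lemma
\ref{lemidentity} gives $\Psi(X,Q)=0$. Since $\R$ is a domain and
$\det Q_{i_0}\neq0$, we conclude that $\xi_\nu\Phi\in\mathfrak{I}$.
\end{proof}

The derivation $\xi_\nu$ is infinitesimal left multiplication by the element
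$(c_iE_{p\nu,\nu})_i$ of $\prod_i\mathfrak{sl}_{d_i}$. Here $E_{p\nu,\nu}$ is an
elementary matrix, and the component is $0$ if $\nu\notin O_i$.

\begin{lemma}\label{lemlie}
These elements generate the Lie algebra $\prod_i\mathfrak{sl}_{d_i}(E)$.
\end{lemma}

\begin{proof}
It suffices to treat one orbit $O$, of length $d\geq2$, which we identify with
$\Z/d$. Let $A=\prod_{i:\,O_i=O}E$ and $c=(c_i)_i\in A^\times$. Admissibility
gives $A=E[c^d]$. The generators are the elements $cE_{l+1,l}$ of
$\mathfrak{sl}_d(A)$.

The iterated bracket of $d-1$ consecutive generators is $c^{d-1}E_{l,l+1}$. Its
bracket with $cE_{l+1,l}$ gives $c^d(E_{l+1,l+1}-E_{l,l})$. Applying this element
$n$ times to $cE_{l+1,l}$ gives $2^nc^{1+nd}E_{l+1,l}$. We thus obtain all of
$A\,E_{l+1,l}$, for every $l$, and these subspaces generate $\mathfrak{sl}_d(A)$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thmind}}

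Put $\delta=\sum_i(d_i^2-1)$. We are in characteristic zero, so Proposition
\ref{propder} and Lemma \ref{lemlie} show that the Zariski closure of $Q$ over
$\K$ is stable under $\prod_i\SL_{d_i}$. The orbits of this group on invertible
matrices are the fibres of $\det$. Hence
\begin{equation}\label{trQ}
\trdeg\big(\K(Q)/\K(\det Q)\big)=\delta .
\end{equation}

It remains to remove the factors $w_\nu$, of which there are at most $e$. Let
$\delta'\leq\delta$ be the transcendence degree of $\K(P)$ over $\K(\det P)$.
Choose a positive multiple $n$ of $p-1$ which exceeds all the differences
$v_p(c_i)-v_p(c_{i'})$. For $0\leq l<N$, the elements $\partial^{ln}x^{i,k}$ are
fixed by $\Delta$, and $\psi$ acts on them by $c_ip^{ln}$. By Proposition
\ref{propmellin}(i), their matrices are the $\Tw^{ln}P_i$, with the rows
multiplied by non-zero elements algebraic over $\K$. Together they form admissible
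data, with the same $w_\nu$.

Let $\K'$ be the field generated by the $w_\nu$ over an algebraic closure of $\K$.
Applying \eqref{trQ} to the new data, we find
\[ \trdeg\Big(\K'\big((\Tw^{ln}P)_{l<N}\big)\Big/
   \K'\big((\det\Tw^{ln}P)_{l<N}\big)\Big)\geq N\delta-e . \]
On the other hand, $\Tw$ is an automorphism of $\R$ which preserves $\K$, so the
left side is at most $N\delta'$. Letting $N$ tend to infinity gives
$\delta'=\delta$. \qed

\subsection{Proof of Theorem \ref{thmloc}}\label{secend}

Write $\mathbf{D}^\dagger(V_a)=D(O_a,c_a)$, with a common $e$, and assume that
$\mu_e\subseteq E$. For each pair $i=(a,j)$, choose a maximal free family of
represented classes in $H^1_\Iw(\qp,V_a(j))$, and let $x^{i,k}$ be their
representatives. This gives data as in \S\ref{secind}, with $O_i=O_a$ and
$c_i=c_ap^{-j}$.

These data are admissible. The pairs $(O_i,c_i^{d_i})$ are distinct, because the
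$V_a$ are pairwise non-isomorphic and the $c_a$ are units. For almost all $\eta$,
the regulators of the chosen classes form a basis of $\D(V_a)$, so
$\det P_i\neq0$ by \eqref{rec} and Proposition \ref{propmellin}(ii). Moreover,
$P_i$ has entries in $\Ed$: if $x$ represents $z$, then $\M(x)=\Tw^{-j}\M(z)$, and
$z$ is bounded.

We may multiply all the $z_{j,k}$ by one non-zero element of $\Lambda$. We can
then assume that their components are $\Lambda$-linear combinations of the chosen
classes; let $C$ be the matrix of coefficients. Let $\mathsf{D}$ be the diagonal
matrix of the $\e_\mu=(X^{1/e})^{(p-1)e\mu}$, and put $u=\mathsf{D}PC$, where the
block $P_{(a,j)}$ is repeated on each copy of $V_a$. The entries of $u$ lie in
$\Ed[X^{1/e}]$. Choose a root $X_\eta^{1/e}$ for each $\eta$. By \eqref{rec} and
Proposition \ref{propmellin}(ii), for almost all $\eta$ we have
\[ v(\eta)=\mathsf{w}_\eta\,u(X_\eta^{1/e}) \]
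up to a non-zero scalar for each $j$. Here $\mathsf{w}_\eta$ is a family, indexed
by $a$, of monomial matrices whose non-zero entries are roots of unity in $E$. It
takes only finitely many values.

Suppose that the implication in the theorem fails for infinitely many $\eta$. We
may assume that $\mathsf{w}_\eta=\mathsf{w}$ for all of them. Then
$\Phi(\mathsf{w}u)\in\Ed[X^{1/e}]\otimes_E\cp$ is a bounded Laurent series with
zeros arbitrarily close to the boundary. Its coefficients lie in a
finite-dimensional $E$-subspace of $\cp$, so their non-zero absolute values form a
discrete subset of $\mathbf{R}_{>0}$. If the series were non-zero, its first
coefficient of maximal absolute value would give a strictly dominant term near the
boundary. Hence $\Phi(\mathsf{w}u)=0$.

Write $\Phi=\sum_r\omega_r\Phi_r$, where the $\Phi_r$ have coefficients in $E$ and
the $\omega_r\in\cp$ are linearly independent over $E$. Then
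$\Phi_r(\mathsf{w}\mathsf{D}PC)=0$ for each $r$. By Theorem \ref{thmind}, $P$ is a
generic point of the geometrically integral variety $\{\det Y=\det P\}$ over
$\K(\det P)$. It remains generic after $X^{1/e}$ is adjoined. So $P$ can be
replaced, in these relations, by any family of matrices with the same
determinants.

We take $(\mathsf{w}\mathsf{D})^{-1}g\,\mathsf{w}\mathsf{D}P$, where
$g\in\G_V^J$ has entries in $E$. This gives $\Phi(g\mathsf{w}u)=0$. Evaluating, we
get $\Phi(g\,v(\eta))=0$ for our characters $\eta$. Such $g$ are Zariski dense in
$\G_V^J$, so the implication holds for these $\eta$, a contradiction. \qed

\section{Regulators of number fields}

\subsection{Global classes}\label{secglob}

Let $V$ be an $E$-linear Artin representation of $\mathrm{Gal}(\overline\Q/\Q)$.
Let $S$ be a finite set of primes containing $p$ and the primes at which $V$
ramifies. We write $H^i(\Z[1/S],\cdot)$ for Galois cohomology with ramification
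restricted to $S$ and infinity. For almost all $\eta$, define
\[ L_j(\eta)=\reg_{j,\eta}\big(\mathrm{loc}_p\,H^1(\Z[1/S],V(j))_\eta\big)
   \subseteq\D(V). \]
Let $k_j$ be the dimension of the $(-1)$-eigenspace of complex conjugation on
$V(j)$.

\begin{lemma}\label{lemglob}
Fix $j\in\Z$. There are classes $z_{j,1},\dots,z_{j,k_j}$ in
$H^1_\Iw(\Z[1/S],V(j))$ such that the following hold for almost all $\eta$.
\begin{itemize}
\item[(i)] The map $\mathrm{loc}_p$ is injective on $H^1(\Z[1/S],V(j))_\eta$, and
the regulators of the $(z_{j,k})_\eta$ form a basis of $L_j(\eta)$.
\item[(ii)] If $V$ has an invariant non-degenerate symmetric form, then
$L_{1-j}(\eta)$ is the orthogonal complement of $L_j(\eta^{-1})$.
\end{itemize}
\end{lemma}

\begin{proof}
We apply the weak Leopoldt theorem (\cite{Iw}, \cite[Thm.~10.3.25]{NSW}) to a
number field which contains $\mu_p$ and trivializes $V$. It shows that
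$H^2_\Iw(\Z[1/S],W)$ is torsion for every Tate twist $W$ of $V$ or of its dual.
For almost all $\eta$, the $\eta^{\pm1}$-parts of the global $H^0$ and $H^2$ of
$V(j)$ and $V^*(1-j)$ therefore vanish. The same is true of the local cohomology
at the primes of $S$ other than $p$, because their decomposition groups in
$\Gamma$ are open.

The Euler characteristic formula now gives $\dim H^1(\Z[1/S],V(j))_\eta=k_j$. By
Poitou--Tate duality, the kernel of $\mathrm{loc}_p$ is dual to a subspace of
$H^2(\Z[1/S],V^*(1-j))_{\eta^{-1}}=0$. Any maximal free family in $H^1_\Iw$ then
satisfies (i).

The dual exponential is adjoint to the exponential, so global reciprocity shows
that the two spaces in (ii) are orthogonal. Their dimensions add up to
$k_{1-j}+k_j=\dim V$.
\end{proof}

Let $\G_V$ be the group attached to the restriction of $V$ to the decomposition
group at $p$.

\begin{theorem}\label{thmglob}
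Suppose that $V$ is tamely ramified at $p$. Let $J\subseteq\Z$ be finite, and let
$Z$ be a closed subvariety of $\prod_{j\in J}\mathrm{Gr}(k_j,\D(V))$. For almost
all $\eta$, if $Z$ contains $(L_j(\eta))_{j\in J}$, then it contains the whole
orbit of this point under $\G_V^J$.
\end{theorem}

\begin{proof}
The subvariety $Z$ is defined by finitely many multihomogeneous polynomials in the
Plücker coordinates. Apply Theorem \ref{thmloc} to each of them, with the
localizations of the classes of Lemma \ref{lemglob}.
\end{proof}

If $V$ is absolutely irreducible at $p$, then $\G_V=\SL(\D(V))$ acts transitively
on each Grassmannian. This proves Theorem \ref{thmB}.

\subsection{Totally ramified fields}\label{secfields}

Let $F$ have degree $e$ prime to $p$ and be totally ramified at $p$. Then
$F\otimes\qp=\qp(\varpi)$, with $\varpi^e\in p\zp^\times$. Write
$\mathrm{Ind}_F^\Q\qp=\qp\oplus V$. The space $\D(V)$ is the subspace of trace
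zero in $F\otimes\cp$, and the natural invariant form on $V$ induces the trace
form on it.

Inertia permutes the conjugates of $\varpi$ cyclically. Its eigenlines in
$V\otimes\cp$ are the lines $\cp\varpi^a$, for $0\neq a\in\Z/e$, and their
characters are distinct. Hence $V$ is multiplicity free at $p$, and its
constituents correspond to the subspaces
\[ W_O=\bigoplus_{a\in O}\cp\,\varpi^a, \]
where $O$ runs through the non-zero orbits of multiplication by $p$ on $\Z/e$.
Thus $\G_V=\prod_O\SL(W_O)$.

Let $j\geq1$. For almost all $\eta$, the space
$H^1(\Z[1/S],(\qp\oplus V)(j))_\eta$ is the $\eta$-part of
$K_{2j-1}(\mathscr{O}_{F_m})\otimes\cp$, and $\reg_{j,\eta}$ is induced by $r_j$.
For $j=1$ this follows from Kummer theory, because the primes of $S$ are finitely
decomposed in the tower. For $j\geq2$ it is a theorem of Soulé \cite{So}.

\begin{proof}[Proof of Corollary \ref{corminors}]
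There is a single non-zero orbit, so $V$ is absolutely irreducible at $p$. For
almost all $\eta$, the rows of the matrix span the subspace
$\cp(1,\dots,1)\oplus L_1(\eta)$ of $\cp^\ell$, which has dimension $r_1+r_2$. The
vanishing of one of its Plücker coordinates is a closed condition on $L_1(\eta)$.
The rows of a Vandermonde matrix show that this condition is not always satisfied.
Now apply Theorem \ref{thmB}.
\end{proof}

\subsection{Kuz'min's conjecture}\label{secK}

\subsubsection{A lemma of linear algebra}

Let $W=\bigoplus_iW_i$ be an orthogonal sum of non-degenerate quadratic spaces
over $\cp$, with $\dim W_i=d_i\geq1$. The space $\bigwedge^kW$ is the orthogonal
sum of the spaces $W(\mathbf{n})=\bigotimes_i\bigwedge^{n_i}W_i$, for
$\sum_in_i=k$. The \emph{support} of a subspace $A\subseteq W$ of dimension $k$ is
the set of $\mathbf{n}$ such that $\bigwedge^kA$ has non-zero projection to
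$W(\mathbf{n})$.

\begin{lemma}\label{lemsupport}
Suppose that at most one of the $W_i$ is a line. If $A$ and $A'$ have the same
support, there is $g\in\prod_i\SL(W_i)$ such that the pairing between $gA$ and
$A'$ is perfect.
\end{lemma}

\begin{proof}
Let $\omega$ and $\omega'$ generate $\bigwedge^kA$ and $\bigwedge^kA'$. The
determinant of the pairing is
\[ \langle g\omega,\omega'\rangle
   =\sum_{\mathbf{n}}\langle g\omega_{\mathbf{n}},\omega'_{\mathbf{n}}\rangle . \]
Each $W(\mathbf{n})$ is an irreducible representation of $\prod_i\SL(W_i)$. So
each term indexed by the support is a non-zero matrix coefficient. It suffices to
find $\mathbf{n}$ in the support such that $W(\mathbf{n})$ is not isomorphic to
$W(\mathbf{n}')$ for any other $\mathbf{n}'$ in the support.

Choose $\mathbf{n}$ so that the number of indices with $0<n_i<d_i$ is maximal.
Suppose that $W(\mathbf{n}')\cong W(\mathbf{n})$, with $\mathbf{n}'\neq\mathbf{n}$
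in the support. For each $i$, either $n_i=n'_i$ or $\{n_i,n_i'\}=\{0,d_i\}$.

Take general bases of the $W_i$. By irreducibility, the Plücker coordinate of $A$
indexed by a set $I$ of basis vectors is non-zero if and only if the type
$(|I\cap W_i|)_i$ of $I$ belongs to the support. Let $I$ and $I'$ be the sets of
types $\mathbf{n}$ and $\mathbf{n}'$ which consist of the first vectors of each
basis. By the Steinitz exchange lemma, we can replace an element of
$I\setminus I'$ by an element of $I'\setminus I$ and keep the coordinate non-zero.
This changes some $n_i=d_i$ into $d_i-1$ and some $n_{i'}=0$ into $1$, with
$i\neq i'$. One of $d_i,d_{i'}$ is at least $2$, which contradicts the choice of
$\mathbf{n}$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thmA}}

We keep the notation of \S\ref{secfields}. After extension of scalars to $\cp$,
the kernel of the norm from $F_m$ to $F_n$ is the sum of the $\eta$-parts for
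$\eta$ of order between $p^{n+1}$ and $p^m$. The form $S_j$ pairs the $\eta$-part
with the $\eta^{-1}$-part, and we must show that this pairing is perfect for
almost all $\eta$.

The summands $\qp$ and $V$ are orthogonal. By Lemma \ref{lemglob}(i), the
regulator is injective on the $\eta$-parts of both. For the summand $\qp$, its
image is the whole line $\D(\qp)$ if $j$ is odd, and zero if $j$ is even, so the
pairing is perfect there. It remains to show that the trace form pairs $L_j(\eta)$
and $L_j(\eta^{-1})$ perfectly inside $\D(V)$.

Since $-1$ is a power of $p$ modulo $e$, each orbit $O$ is stable under
$a\mapsto-a$. The $W_O$ are therefore non-degenerate and mutually orthogonal. The
only one which can be a line is $W_{\{e/2\}}$.

Let $\tau\in\mathrm{Gal}(\overline\Q_p/\qp)$ act as inversion on the roots of
unity of $p$-power order. (The conjugacy over $\qp$ of a character and its inverse
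is also used by Kuz'min in \cite[\S4]{K5}.) We let $\tau$ act on the coefficient
field $\cp$. It preserves each $W_O$, and it takes $L_j(\eta)$ to
$L_j(\eta^{-1})$. These two spaces thus have the same support. By Lemma
\ref{lemsupport}, there is $g\in\G_V$ such that $gL_j(\eta)$ pairs perfectly with
$L_j(\eta^{-1})$. By Lemma \ref{lemglob}(ii), this means that
\[ gL_j(\eta)\cap L_{1-j}(\eta)=0 . \]

Let $J=\{j,1-j\}$, and let $Z$ be the variety of pairs of subspaces with non-zero
intersection. We have just seen that, for almost all $\eta$, the orbit of
$(L_j(\eta),L_{1-j}(\eta))$ under $\G_V^J$ is not contained in $Z$. Theorem
\ref{thmglob} gives $L_j(\eta)\cap L_{1-j}(\eta)=0$ for almost all $\eta$. By
Lemma \ref{lemglob}(ii) again, the pairing between $L_j(\eta)$ and
$L_j(\eta^{-1})$ is perfect. \qed

\end{document}
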